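\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Dynamics of a viscous gas in a periodic porous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the isentropic compressible Navier--Stokes equations with no-slip walls in an unbounded periodic domain, such as a pipe, a layer or a three-dimensional porous medium. For every adiabatic exponent $\gamma>3/2$, we find the exact decay rate of the energy of weak solutions with finite mass and energy. We then prove that the density converges to the Barenblatt solution of the porous medium equation and that the velocity obeys Darcy's law. The convergence is algebraic if the initial density has a moment of positive order. The data may be large, and no bound on the density is assumed.
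\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are interested in the compressible Navier--Stokes system
\begin{subequations}\label{NS}
\begin{align}
&\partial_t\rho+\Div(\rho u)=0,\label{continuity}\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\rho^\gamma=\mu\Delta u+\lambda\nabla\Div u,\label{momentum}
\end{align}
\end{subequations}
with $u=0$ on $\partial\Omega$, $(\rho,\rho u)(0)=(\rho_0,J_0)$, $\mu>0$, $\lambda\ge0$ and $\gamma>3/2$. The domain $\Omega\subset\R^3$ is periodic in $k\in\{1,2,3\}$ directions and bounded in the others, and the total mass is finite. This describes a quantity of gas released in a pipe ($k=1$), between two walls ($k=2$), or in the pores of a solid ($k=3$).

In applications, \eqref{momentum} is usually replaced by Darcy's law, which makes the mean velocity proportional to $-\nabla\rho^\gamma$. This leads to the porous medium equation
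\begin{equation}\label{PME}
\theta\,\partial_tV=\Div(VK\nabla V^\gamma)\qquad\text{in }\R^k,
\end{equation}
where $\theta$ is the porosity and $K$ the permeability (see \cite{Muskat,Vazquez}). The nonnegative integrable solutions of \eqref{PME} converge to the self-similar solution of Barenblatt \cite{Barenblatt}, see \cite{FK,CT,Otto}. We ask whether this law holds for the gas itself, that is, for \eqref{NS} in a fixed domain and with arbitrary data.

When friction is modeled by a damping term in the one-dimensional Euler equations, convergence to the Barenblatt solution is proved in \cite{HMP,HPW}. For \eqref{NS}, the link with \eqref{PME} has been studied through homogenization, where the pore size tends to zero on a fixed time interval. This limit was obtained by Masmoudi \cite{Masmoudi} for $\gamma\ge3$. Under suitable scalings of the inertia, it has since been proved with a rate for $\gamma\ge2$ and regular limit solutions \cite{HNO}, and without a rate for $\gamma>9/5$ \cite{GBNN}. These theorems assume that the initial energy is bounded at the macroscopic scale. They do not apply to a single solution observed at large times, since its rescaled data converge to a Dirac mass and their energy diverges.

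Global weak solutions of \eqref{NS} were constructed by Lions \cite{Lions} and, for all $\gamma>3/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Their convergence to a state of rest was proved by compactness in \cite{FP}. For exponential rates in bounded domains we refer to \cite{FZZ}, where the density is assumed bounded, and to the recent paper \cite{SX}. In layers and cylinders, Kagei \cite{Kagei} and Kagei and Nukumizu \cite{KN} showed that small smooth perturbations of a positive constant density behave like solutions of a heat equation. For a finite mass of gas in such domains, we know of no earlier decay rate or asymptotic profile.

We obtain both here, in the whole range $\gamma>3/2$. The main step is to show that the oscillation of the pressure over neighboring cells, integrated over all future times, is bounded by the present energy. This oscillation is a Dirichlet form, and an argument in the manner of Nash \cite{Nash} gives the optimal decay. The decay is exactly what is needed to compare the rescaled flow with a solution of \eqref{PME}. Several of our tools are classical: Bogovskii test functions, used for pressure estimates in \cite{FNP} and for decay in \cite{FZZ}, the oscillating test functions of Tartar \cite{Tartar}, also used in \cite{Masmoudi,HNO}, the rescaling method of \cite{FK}, and Oleinik's uniqueness argument for \eqref{PME} (see \cite{Vazquez}).

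Section 2 contains the definitions and the statements. Section 3 deals with equation \eqref{PME} and its approximate solutions. The decay of the energy is proved in Section 4, and the convergence to the Barenblatt solution in Section 5. Section 6 checks that the solutions under study exist for all data.

\section{Basic properties and main results}

We write $x=(x',x'')\in\R^k\times\R^{3-k}$ and identify $\R^k$ with $\R^k\times\{0\}$.

\begin{assumption}\textbf{(Geometry).}\label{geometry}\\
The set $\Omega\ne\R^3$ is a connected open set of class $C^\infty$. It is invariant under translations by $\Z^k$, and $x''$ is bounded on $\Omega$.
\end{assumption}

This is assumed throughout. For $n\in\Z^k$ we set $Y_n=\{x\in\Omega: x'\in n+[0,1)^k\}$ and $\theta=|Y_0|$. With $J=\rho u$, the mass, the energy and the viscous form are
\[
M=\int_\Omega\rho\,dx,\qquad E(t)=\int_\Omega\Big(\frac{|J|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\Big)dx,\qquad a(u,v)=\mu\nabla u:\nabla v+\lambda\Div u\Div v .
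\]
The data satisfy $\rho_0\ge0$, $J_0=0$ where $\rho_0=0$, $0<M<\infty$ and $E_0:=E(0)<\infty$. We use the notion of solution of \cite{FNP}.

\begin{definition}\label{weak}
A pair $(\rho,u)$ is a \textbf{finite energy weak solution} of \eqref{NS} if the following holds.
\begin{enumerate}[label=(\roman*)]
\item We have $0\le\rho\in L^\infty(0,\infty;L^1\cap L^\gamma(\Omega))$ and $u\in L^2(0,\infty;H^1_0(\Omega))$. The functions $\rho$ and $J$ are weakly continuous in time, in $L^\gamma$ and $L^{2\gamma/(\gamma+1)}$ respectively, and take the initial data.
\item After extension by zero,
\begin{equation}\label{renorm}
\partial_tb(\rho)+\Div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\Div u=0\quad\text{in }\mathcal D'((0,\infty)\times\R^3)
\end{equation}
for $b(z)=z$, and for every $b\in C^1([0,\infty))$ which is constant for large $z$.
\item Equation \eqref{momentum} holds in $\mathcal D'((0,\infty)\times\Omega)$.
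\item For $t_1=0$ and for almost every $t_1>0$, and for all $t_2\ge t_1$,
\begin{equation}\label{energy}
E(t_2)+\int_{t_1}^{t_2}\!\!\int_\Omega a(u,u)\,dx\,dt\le E(t_1).
\end{equation}
\end{enumerate}
\end{definition}

Since $\|J(t)\|_{L^1}^2\le2E_0\|\rho(t)\|_{L^1}$, equation \eqref{continuity} may be tested with bounded smooth functions having a bounded gradient. In particular the mass is conserved. Such solutions exist for all data (Proposition \ref{existence}). They are not known to be unique, and our results apply to each of them. We set
\[
\alpha=\frac1{k\gamma+2},\qquad \omega=k(\gamma-1)\alpha .
\]

\begin{theorem}\textbf{(Decay of the energy).}\label{theorem1}\\
There exists $C=C(\Omega,\gamma,\mu,\lambda,M,E_0)$ such that every finite energy weak solution satisfies
\[
E(t)+\int_t^\infty\|u\|_{H^1(\Omega)}^2\,dt'\le C(1+t)^{-\omega}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

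To describe the profile, let $(w_i,\pi_i)$, $1\le i\le k$, be the $\Z^k$-periodic solutions of the Stokes problems
\begin{equation}\label{cell}
-\mu\Delta w_i+\nabla\pi_i=e_i,\quad\Div w_i=0\quad\text{in }\Omega,\qquad w_i=0\quad\text{on }\partial\Omega .
\end{equation}
They are smooth up to the boundary. The permeability is the symmetric $k\times k$ matrix
\[
K_{ij}=\int_{Y_0}w_i\cdot e_j\,dx=\mu\int_{Y_0}\nabla w_i:\nabla w_j\,dx .
\]
It is positive definite. Indeed, if $K\xi\cdot\xi=0$, the periodic function $\sum\xi_i\pi_i$ has gradient $\xi$ on the connected set $\Omega$, which forces $\xi=0$. The Barenblatt solution of \eqref{PME} is
\begin{equation}\label{barenblatt}
B(t,x')=t^{-k\alpha}\Big(c_M-\frac{\alpha\theta}2\,\frac{K^{-1}x'\cdot x'}{t^{2\alpha}}\Big)_+^{1/\gamma},
\end{equation}
where $c_M$ is fixed by $\theta\int_{\R^k}B\,dx'=M$. We also regard $B$ as a function on $\Omega$. Finally we set
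\[
\mathfrak m(r)=\int_{|x'|>r}\rho_0\,dx,\qquad \delta(t)=\frac1t+\mathfrak m(t^{\alpha/2}),
\]
so that $\delta(t)\to0$ as $t\to\infty$ for all data.

\begin{theorem}\textbf{(Barenblatt behavior).}\label{theorem2}\\
There exist $\sigma=\sigma(k,\gamma)>0$ and $C=C(\Omega,\gamma,\mu,\lambda,M,E_0)$ such that every finite energy weak solution satisfies, for all $t\ge1$,
\begin{equation}\label{main}
\|\rho(t)-B(t)\|_{L^1(\Omega)}+t^\omega\|\rho(t)-B(t)\|_{L^\gamma(\Omega)}^\gamma+t^\omega\int_\Omega\frac{|J(t)|^2}{\rho(t)}\,dx\le C\delta(t)^\sigma
\end{equation}
and
\begin{equation}\label{darcy}
t^\omega\int_t^{2t}\Big\|u+\sum_{i=1}^kw_i\,\partial_iB^\gamma\Big\|_{L^2(\Omega)}^2dt'\le C\delta(t)^\sigma .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{main}, $t^\omega E(t)$ converges to $\frac\theta{\gamma-1}\int_{\R^k}B(1)^\gamma>0$. The rate of Theorem \ref{theorem1} is therefore attained by every solution.
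\end{remark}

\begin{remark}
If $|x'|^\kappa\rho_0\in L^1$ for some $\kappa>0$, the convergence is algebraic. Some dependence on the tail of $\rho_0$ is necessary, since \eqref{tight} below gives $\|\rho(t)-B(t)\|_{L^1}\ge\mathfrak m(2t)-Ct^{\alpha-1}$ for large $t$. The exponent $\sigma$ given by our proof is small, and we do not determine its best value.
\end{remark}

\begin{remark}\textit{(Pipes and layers)}\\
In a straight pipe or a flat layer, the $w_i$ are the Poiseuille flows. One has $K/\theta=r^2/(8\mu)$ in a circular pipe of radius $r$, and $K/\theta=\frac{d^2}{12\mu}\mathrm{Id}$ in a layer of thickness $d$. The gas spreads over distances $t^{1/(\gamma+2)}$ in a pipe, $t^{1/(2\gamma+2)}$ in a layer and $t^{1/(3\gamma+2)}$ in a porous medium. The viscosity $\lambda$ does not enter the limit.
\end{remark}

From now on, $X\lesssim Y$ means $X\le CY$ with $C$ as in the theorems. The letters $\sigma\in(0,1]$ and $N\ge1$ denote exponents which depend only on $k$ and $\gamma$ and may change from line to line. On a time interval $[1,S]$ with $S\ge2$, we write $X\preceq Y$ for $X\lesssim S^NY$, and $\|\cdot\|_\ell$ denotes the $L^\ell$ norm in space and time. We fix a standard even mollifier $\eta_h\ge0$ on $\R^k$, supported in $\{|y|\le h\}$.

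\section{Barenblatt solutions}

\subsection{Exact solutions}

Equation \eqref{PME} reads $\partial_sV=LV^{\gamma+1}$, with $L=\frac\gamma{(\gamma+1)\theta}\Div(K\nabla\,\cdot\,)$. A linear change of variables turns $L$ into the Laplacian. We may thus use the following known facts about the weak solution $V(s,y)$ with datum $0\le V_0\in L^1\cap L^\infty(\R^k)$. The first three can be found in \cite{Vazquez}, and the last one is the entropy decay of \cite{CT,Otto}.
\begin{enumerate}[label=(P\arabic*)]
\item The flow conserves mass and is a contraction in $L^1$.
\item $\|V(s)\|_{L^\infty}\lesssim\|V_0\|_{L^1}^{2\alpha}s^{-k\alpha}$.
\item $\sup_s\|V(s)\|_{L^\gamma}^\gamma+\int_0^\infty\|\nabla V^\gamma\|_{L^2}^2ds\lesssim\|V_0\|_{L^\gamma}^\gamma$.
\item If $\theta\int V_0=M$ and $\int(|y|^2V_0+V_0^{\gamma+1})\lesssim1$, then $\|V(s)-B(s+1)\|_{L^1}\lesssim(1+s)^{-\sigma}$.
\end{enumerate}
We also see from \eqref{barenblatt} that $\|\partial_sB(s)\|_{L^1}\lesssim1/s$.

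\begin{lemma}\label{attraction}
If $\theta\int V_0\le M$, then for all $\Lambda>0$ and $s>0$,
\[
\|V(s)-B(s)\|_{L^1}\lesssim\Big(M-\theta\int_{|y|\le\Lambda}V_0\,dy\Big)+\big(\Lambda^{1/\alpha}/s\big)^\sigma .
\]
\end{lemma}

\begin{proof}
The scaling $V\mapsto\Lambda^kV(\Lambda^{1/\alpha}s,\Lambda y)$ reduces the claim to $\Lambda=1$, and it is trivial for $s\le1$. Replace $V_0$ by $(V_0+c)\one_{|y|\le1}$, with $c\ge0$ chosen so that the integral is $M/\theta$. By (P1), this costs the first term. For the new solution, (P2) gives
\[
\frac d{ds}\int|y|^2V\lesssim\int V^{\gamma+1}\lesssim s^{2\alpha-1}.
\]
Hence (P4) applies with the datum $V(1)$.
\end{proof}

\subsection{Approximate solutions}

We will use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\int_{\R^k}|f|^{2+2/k}\lesssim\|\nabla f\|_{L^2}^2\|f\|_{L^1}^{2/k}.
\end{equation}
Applied to multilinear interpolants, it also gives the same inequality on $\Z^k$, with finite differences. We set $\ell_*=\gamma(2+2/k)$ and note that $\ell_*\ge8\gamma/3>\gamma+2$.

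Let $0\le\beta\le1$, and let $f\ge0$ be a function on $[1,S]\times\R^k$ such that
\begin{equation}\label{H}
\sup_s\|f(s)\|_{L^1\cap L^\gamma}+\|f\|_{\ell_*}\preceq1,\qquad\|f^\gamma(\cdot,\cdot+z)-f^\gamma\|_2\preceq|z|+\beta\quad(z\in\R^k).
\end{equation}
Since $|X-Y|^\gamma\le|X^\gamma-Y^\gamma|$ for $X,Y\ge0$, the increments of $f$ are $\preceq(|z|+\beta)^{1/\gamma}$ in $L^{2\gamma}$. Interpolation with $L^1$ or $L^{\ell_*}$ then gives
\begin{equation}\label{translation}
\|f(\cdot,\cdot+z)-f\|_\ell\preceq(|z|+\beta)^\sigma\qquad\text{for }\ell\in\{2,\gamma+1,\gamma+2\}.
\end{equation}

\begin{lemma}\label{stability}
Let $\varrho$ satisfy \eqref{H} with $0<\beta\le1$, and let $\varrho(1)$ be bounded. Assume that for all $s\in[1,S]$ and all smooth $\psi\in W^{3,\infty}(\R^k)$,
\begin{equation}\label{approx}
\Big|\int(\varrho(s)-\varrho(1))\psi\,dy-\int_1^s\!\!\int\varrho^{\gamma+1}L\psi\,dy\,ds'\Big|\preceq\beta\|\psi\|_{W^{3,\infty}} .
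\end{equation}
Then the solution $V$ of \eqref{PME} with $V(1)=\varrho(1)$ satisfies $\|\varrho-V\|_\gamma\preceq\beta^\sigma$.
\end{lemma}

\begin{proof}
By (P1), (P3) and \eqref{GN}, $V$ satisfies \eqref{H} and \eqref{approx} with $\beta=0$. Let $\beta\le h\le1$, and set
\[
F=\varrho^{\gamma+1}-V^{\gamma+1},\qquad Z(s)=\int_1^s\eta_h*F\,ds' .
\]
For each $s$, subtract the two relations \eqref{approx} with $\psi=\eta_h*\eta_h*F(s)$. Integrating in $s$, we find
\[
\int_1^S\!\!\int(\varrho-V)\,\eta_h*\eta_h*F-\int_1^S\!\!\int Z\,L\partial_sZ\preceq\beta h^{-N}\|F\|_1\preceq\beta h^{-N}.
\]
The second integral equals $\frac12\int Z(S)LZ(S)\le0$, so it may be dropped. By \eqref{translation} with $\ell=\gamma+2$, and since $\|F\|_{(\gamma+2)/(\gamma+1)}\preceq1$, removing the mollifiers from the first integral costs $\preceq h^\sigma$. Therefore
\[
\|\varrho-V\|_{\gamma+2}^{\gamma+2}\le\int_1^S\!\!\int(\varrho-V)F\preceq h^\sigma+\beta h^{-N}.
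\]
We take $h=\beta^{1/(2N)}$ and interpolate with $L^1$.
\end{proof}

\section{Decay of the energy}

\subsection{Oscillation of the pressure}

There is a bounded connected Lipschitz domain $\Omega_0\subset\Omega$ which contains $\Omega\cap\{x'\in(-2,2)^k\}$. Indeed, for $r$ large this set lies in a single component of $\Omega\cap\{|x'|<r\}$, and by Sard's theorem we may choose $r$ so that $\{|x'|=r\}$ is transverse to $\partial\Omega$. The domains $\Omega_n=\Omega_0+n$ have bounded overlap. As $u$ vanishes on a part of $\partial\Omega_n$ of positive area,
\begin{equation}\label{poincare}
\|u\|_{L^6(\Omega_n)}\lesssim\|\nabla u\|_{L^2(\Omega_n)},\qquad\|u\|_{L^2\cap L^6(\Omega)}\lesssim\|\nabla u\|_{L^2(\Omega)}.
\end{equation}
Primes on exponents denote H\"older conjugates. Since $2<2\gamma'<6$,
\begin{equation}\label{kinetic}
\int_\Omega\rho|u|^2\le\|\rho\|_{L^\gamma}\|u\|_{L^{2\gamma'}}^2\lesssim\|\nabla u\|_{L^2}^2 .
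\end{equation}

Let $\mathcal B_n$ be the Bogovskii operator of $\Omega_0$, translated to $\Omega_n$. It is linear, and for $1<\ell<\infty$ and $g\in L^\ell(\Omega_n)$ with zero mean it satisfies (see \cite{GHH})
\begin{equation}\label{bog}
\Div\mathcal B_ng=g,\qquad\|\mathcal B_ng\|_{W^{1,\ell}_0(\Omega_n)}\le C_\ell\|g\|_{L^\ell},\qquad\|\mathcal B_ng\|_{L^\ell}\le C_\ell\|g\|_{(W^{1,\ell'}(\Omega_n))^*}.
\end{equation}

Choose $0\le\chi\in C_c^\infty((-2,2)^k)$, positive on $[-1,1]^k$, such that the functions $\chi_n(x)=\chi(x'-n)$ have sum $1$. Then $\int_\Omega\chi_n=\theta$. We set $\langle g\rangle_n=\theta^{-1}\int_\Omega\chi_ng$ and $Q=\sum_nQ_n$, where
\[
Q_n(f,g)=\int_\Omega\chi_nf\,(g-\langle g\rangle_n)=\frac1{2\theta}\iint_{\Omega\times\Omega}\chi_n(x)\chi_n(z)(f(x)-f(z))(g(x)-g(z))\,dx\,dz .
\]

The pressure $p=\rho^\gamma$ is only known to be integrable, so we truncate it. Fix $6\le q<\infty$ with $\frac1\gamma+\frac13+\frac1q\le1$, which is possible as $\gamma>3/2$. Let $A=4M/\theta$, and
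\[
b(z)=z^\gamma\quad(z\le A),\qquad b(z)=A^\gamma\big(1+q((z/A)^{\gamma/q}-1)\big)\quad(z\ge A).
\]
This function is $C^1$ and satisfies
\begin{equation}\label{b}
0\le b'(z)\le\gamma z^{\gamma-1},\qquad zb'(z)\le\gamma b(z),\qquad b(z)^\ell\lesssim z^\gamma\quad(1\le\ell\le q).
\end{equation}
We write $b$ for $b(\rho)$. By the first property, $0\le Q_n(b,b)\le Q_n(p,b)$. The quantity that plays the role of the dissipation is
\[
D(t)=\|\nabla u(t)\|_{L^2(\Omega)}^2+Q(p(t),b(t)).
\]

\begin{proposition}\label{pressure}
For $t_1=0$ and for almost every $t_1>0$, we have $\int_{t_1}^\infty D\,dt\lesssim E(t_1)$.
\end{proposition}

\begin{proof}
We test \eqref{momentum} with $\Phi_n=\mathcal B_n[\chi_n(b-\langle b\rangle_n)]$, which is justified at the end of the proof. For almost all $t_1<t_2$, this gives
\begin{equation}\label{tested}
\int_{t_1}^{t_2}Q_n(p,b)\,dt=\Big[\int J\cdot\Phi_n\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\big(a(u,\Phi_n)-\rho u\otimes u:\nabla\Phi_n-\rho u\cdot\partial_t\Phi_n\big).
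\end{equation}
In the next three estimates, all norms are taken on $\Omega_n$. By \eqref{bog},
\[
\int|a(u,\Phi_n)|\le C\|\nabla u\|_{L^2}Q_n(b,b)^{1/2}\le\tfrac12Q_n(p,b)+C\|\nabla u\|_{L^2}^2 .
\]
Since $\|b\|_{L^q}\lesssim1$ by \eqref{b},
\[
\int\rho|u|^2|\nabla\Phi_n|\lesssim\|\rho\|_{L^\gamma}\|u\|_{L^6}^2\|b\|_{L^q}\lesssim\|\nabla u\|_{L^2}^2 .
\]
Next, let $\frac1\ell=\frac16+\frac1q$. For $f\in W^{1,\ell'}(\Omega_n)$ set $g=\chi_n(f-\langle f\rangle_n)$. By \eqref{renorm},
\[
\frac d{dt}\int\chi_n(b-\langle b\rangle_n)f=\frac d{dt}\int bg=\int bu\cdot\nabla g-\int(\rho b'-b)\,g\Div u .
\]
Because $W^{1,\ell'}$ embeds in $L^{2q/(q-2)}$, the right side is $\lesssim\|b\|_{L^q}\|\nabla u\|_{L^2}\|f\|_{W^{1,\ell'}}$. The last bound in \eqref{bog} then yields $\|\partial_t\Phi_n\|_{L^\ell}\lesssim\|\nabla u\|_{L^2}$, so
\[
\int\rho|u||\partial_t\Phi_n|\lesssim\|\rho\|_{L^\gamma}\|u\|_{L^6}\|\partial_t\Phi_n\|_{L^\ell}\lesssim\|\nabla u\|_{L^2}^2 .
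\]
Finally, by the bounded overlap and \eqref{b}, now with norms on $\Omega$,
\[
\sum_n\int|J||\Phi_n|\lesssim\|\sqrt\rho u\|_{L^2}\|\rho\|_{L^\gamma}^{1/2}\|b\|_{L^{2\gamma'}}\lesssim E^{\frac12+\frac1{2\gamma}+\frac1{2\gamma'}}=E .
\]
We sum \eqref{tested} over $n$, use \eqref{energy}, and let $t_2\to\infty$. The case $t_1=0$ follows since $E(t_1)\le E_0$.

To justify the computation, first replace $b$ by the bounded function $b_j$ with $b_j(0)=0$ and $b_j'(z)=b'(z)\zeta(z/j)$, where $0\le\zeta\le1$ is a cutoff equal to $1$ near $0$. Then \eqref{renorm} applies. We have $0\le b_j'\le b'$ and $b_j\le b$, so all the bounds above are uniform in $j$. Next, mollify \eqref{momentum} and $\Phi_n$ in time. At each time the gradient of the mollified pressure lies in $W^{-1,q'}(\Omega_n)$, because all the other terms of the equation do. A distribution with this property belongs to $L^{q'}(\Omega_n)$, see \cite{AG}. Hence the mollified equation may be tested in $W^{1,q}_0(\Omega_n)$. As $\Div\Phi_n$ is bounded, the pressure term converges when the mollification is removed, and the resulting inequality holds at Lebesgue times $t_1,t_2$. We conclude by Fatou's lemma as $j\to\infty$.
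\end{proof}

\subsection{A Nash inequality}

We introduce the truncated density $\tilde\rho=b^{1/\gamma}\le\rho$, which equals $\rho$ where $\rho\le A$. Let $r_n$ be its mean on $Y_n$, and let $\bar\rho(x')=r_n$ on $n+[0,1)^k$. We shall use twice that, for $f\ge0$ on a probability space and $c\ge0$,
\begin{equation}\label{mean}
\big|(\mathbb Ef^{1/\gamma})^\gamma-c\big|\le\gamma\,\mathbb E|f-c| .
\end{equation}
The upper bound on $(\mathbb Ef^{1/\gamma})^\gamma$ follows from Jensen's inequality. For $c>0$, the lower bound follows from $f^{1/\gamma}\ge c^{1/\gamma}(1-(c-f)_+/c)$ and Bernoulli's inequality.

\begin{lemma}\label{cells}
For almost every $t$,
\begin{gather}
\int_\Omega|\tilde\rho^\gamma-\bar\rho^\gamma|^2dx+\sum_n\sum_{i=1}^k|r_n^\gamma-r_{n-e_i}^\gamma|^2\lesssim D,\label{osc}\\
\int_{\rho>A}\big(\rho^\gamma+\rho^{\gamma+\gamma/q}+\rho|u|\big)dx\lesssim D .\label{high}
\end{gather}
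\end{lemma}

\begin{proof}
By \eqref{mean}, $|b(x)-r_n^\gamma|\le\gamma\theta^{-1}\int_{Y_n}|b(x)-b(z)|\,dz$. Since $\chi_n\gtrsim1$ on $Y_n\cup Y_{n-e_i}$, the integral of $|b-r_n^\gamma|^2$ over this set is $\lesssim Q_n(b,b)$. Summing, and using the triangle inequality on $Y_{n-e_i}$, we get \eqref{osc}.

The set $\{\rho>A/2\}$ has measure at most $2M/A=\theta/2$, so $\int_{\rho\le A/2}\chi_n\ge\theta/2$. If $\rho(x)>A$ and $\rho(z)\le A/2$, then $(p(x)-p(z))(b(x)-b(z))\gtrsim p(x)b(x)$. Hence $\int_{\rho>A}pb\lesssim Q(p,b)$, which bounds the first two terms of \eqref{high}. For the third, let $I=\int_{\rho>A}p\lesssim\min(1,D)$. Then
\[
\int_{\rho>A}\rho|u|\le\|\rho\one_{\rho>A}\|_{L^{6/5}}\|u\|_{L^6}\lesssim I^{5/6}D^{1/2}\lesssim D.\qedhere
\]
\end{proof}

\begin{lemma}\label{nash}
For almost every $t$, we have $E^{1+1/\omega}\lesssim D$.
\end{lemma}

\begin{proof}
By \eqref{kinetic} and \eqref{high}, $E\lesssim D+\|\tilde\rho-\bar\rho\|_{L^\gamma}^\gamma+X$, where $X=\sum_nr_n^\gamma$. Interpolation between $L^1$ and $L^{2\gamma}$, together with \eqref{osc}, gives
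\[
\|\tilde\rho-\bar\rho\|_{L^\gamma}^\gamma\lesssim D^{(\gamma-1)/(2\gamma-1)}.
\]
Since $\sum r_n\le M/\theta$, H\"older's inequality, the discrete form of \eqref{GN} and \eqref{osc} give
\[
X^{(\ell_*-1)/(\gamma-1)}\lesssim\sum_nr_n^{\ell_*}\lesssim DX^{2/k}.
\]
Now
\[
\frac{\ell_*-1}{\gamma-1}-\frac2k=\frac{2\gamma-1+2/k}{\gamma-1}=1+\frac1\omega,
\]
so $X\lesssim D^{\omega/(1+\omega)}$. This is the smallest of the three exponents of $D$, which proves the lemma if $D\le1$. If $D>1$ we use $E\le E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Let $F(t)=\int_t^\infty D$. By Proposition \ref{pressure} and Lemma \ref{nash}, $F(0)\lesssim1$ and $F^{1+1/\omega}\lesssim-F'$ almost everywhere. Therefore
\begin{equation}\label{decayD}
\int_t^\infty D\,dt'\lesssim(1+t)^{-\omega}.
\end{equation}
By \eqref{energy} and Lemma \ref{nash}, $tE(t)^{1+1/\omega}\lesssim F(t/2)\lesssim t^{-\omega}$ for every $t>0$. Thus $E(t)\lesssim t^{-\omega}$, and we conclude with \eqref{poincare}.
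\end{proof}

\section{Long-time behavior}

\subsection{Scaling}

Let $T\ge1$ and $\eps=T^{-\alpha}$, so that $T^{-1}=\eps^{k\gamma+2}$ and $T^{-\omega}=\eps^{k(\gamma-1)}$. We use the time $s=t/T\in[1,S]$, the macroscopic variable $y=\eps x'$, and the measure $d\nu=\eps^kdx$ on $\Omega$. We set
\[
(R,\tilde R)(s,x)=\eps^{-k}(\rho,\tilde\rho)(Ts,x),\qquad U(s,x)=\eps Tu(Ts,x),\qquad\varrho(s,y)=\eps^{-k}\bar\rho(Ts,y/\eps).
\]
This scaling leaves $B$ unchanged, and \eqref{NS} becomes
\begin{subequations}
\begin{align}
&\partial_sR+\eps^{-1}\Div_x(RU)=0,\label{scont}\\
&\eps^kT^{-1}\big(\partial_s(RU)+\eps^{-1}\Div_x(RU\otimes U)\big)+\eps^{-1}\nabla_xR^\gamma=\mu\Delta_xU+\lambda\nabla_x\Div_xU.\label{smom}
\end{align}
\end{subequations}
Formally, the inertia disappears as $\eps\to0$, the pressure becomes constant on each cell, and $U$ is given by \eqref{cell}. We now make this precise.

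Norms on $\Omega$ are taken with respect to $\nu$. A function of $y$ is also viewed as a function on $\Omega$. Since $x''$ is bounded, its $L^\ell(\nu)$ norm is controlled by its $L^\ell(\R^k)$ norm.

\begin{lemma}\label{scaled}
The function $\varrho$ satisfies \eqref{H} with $\beta=\eps$. Moreover,
\begin{gather}
\|U\|_2+\|\nabla_xU\|_2+\eps^k\|R|U|^2\|_1\lesssim1,\label{s1}\\
\|\tilde R^\gamma-\varrho^\gamma\|_2+\|(R^\gamma+R|U|)\one_{\rho>A}\|_1\lesssim\eps,\label{s2}\\
\|\tilde R-\varrho\|_2+\|R-\varrho\|_\gamma\preceq\eps^\sigma,\qquad\|\tilde R\|_{2\gamma}+\|RU\|_1\preceq1,\label{s3}
\end{gather}
and for every $s\ge1$ and $f\in W^{1,\infty}(\R^k)$,
\begin{equation}\label{s4}
\Big|\int_\Omega R(s)f\,d\nu-\theta\int_{\R^k}\varrho(s)f\,dy\Big|\lesssim\eps^{1/2}\|f\|_{W^{1,\infty}} .
\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{poincare}, \eqref{kinetic}, \eqref{osc} and \eqref{high} over $t\ge T$, use \eqref{decayD}, and change variables. This gives \eqref{s1}, \eqref{s2} and
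\[
\|\varrho^\gamma(\cdot,\cdot+\eps e_i)-\varrho^\gamma\|_2\lesssim\eps .
\]
Since $\varrho$ is constant on cubes of side $\eps$, the second bound in \eqref{H} follows. The conservation of mass and Theorem \ref{theorem1} bound $\varrho(s)$ in $L^1\cap L^\gamma$. The discrete form of \eqref{GN} then bounds $\|\varrho\|_{\ell_*}$. We obtain \eqref{s3} from \eqref{s1} and \eqref{s2} by interpolation between $L^1$ and $L^{2\gamma}$.

For \eqref{s4}, we have $\int(R-\tilde R)\,d\nu\le\int_{\rho>A}\rho\,dx\lesssim E(Ts)\lesssim\eps^{k(\gamma-1)}\le\eps^{1/2}$. Moreover, $\tilde R\,d\nu$ and $\theta\varrho\,dy$ have the same mass on each cell, where $f$ varies by at most $C\eps\|\nabla f\|_{L^\infty}$.
\end{proof}

With $S=2$, the bound on $RU$ reads $\int_T^{2T}\|J\|_{L^1}dt\lesssim T^\alpha$. Summing over dyadic intervals and using \eqref{continuity}, we get for bounded Lipschitz $f$
\begin{equation}\label{tight}
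\Big|\int_\Omega(\rho(t)-\rho_0)f(x')\,dx\Big|\lesssim t^\alpha\|\nabla f\|_{L^\infty},\qquad t\ge1 .
\end{equation}

\subsection{The macroscopic equation}

For $\varphi:[1,S]\times\R^k\to\R^k$, let
\[
\Psi_\varphi(s,x)=\sum_{i=1}^kw_i(x)\varphi_i(s,\eps x'),\qquad[\varphi]=\sup_s\|\varphi(s)\|_{W^{2,\infty}\cap H^1}+\eps^{k/2}\|\partial_s\varphi\|_{L^2_sL^\infty_y}.
\]
We also define $U^\flat\in\R^k$ by $U^\flat_i=U\cdot(e_i-\nabla\pi_i)$. The next lemma is a weak form of Darcy's law.

\begin{lemma}\label{weakdarcy}
For $1\le s\le S$, the three quantities
\[
\int_1^s\!\!\int_\Omega U^\flat\cdot\varphi\,d\nu\,ds',\qquad\int_1^s\!\!\int_\Omega a(U,\Psi_\varphi)\,d\nu\,ds',\qquad\int_1^s\!\!\int_{\R^k}\varrho^\gamma\Div(K\varphi)\,dy\,ds'
\]
differ from one another by $\preceq\eps[\varphi]$.
\end{lemma}

\begin{proof}
Since $\Div w_i=0$,
\[
a(U,\Psi_\varphi)=\sum_i\mu\nabla w_i:\nabla_x(\varphi_iU)+O\big(\eps|\nabla\varphi|(|U|+|\nabla_xU|)\big).
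\]
By \eqref{cell}, the sum has the same integral as $U^\flat\cdot\varphi$. With \eqref{s1}, this compares the first two quantities.

The field $\Psi_\varphi$ is Lipschitz in $x$, lies in $H^1$ and vanishes on $\partial\Omega$. Cutting it off near $\partial\Omega$ and at infinity keeps its gradient bounded, so it is an admissible test function in \eqref{smom}. By \eqref{s1}, the inertial terms contribute at most a constant times
\[
\eps^kT^{-1}\Big(\sup_s\|RU(s)\|_{L^1}+\eps^{-k/2}\|R|U|^2\|_1^{1/2}+\eps^{-1}\|R|U|^2\|_1\Big)[\varphi]\lesssim\eps[\varphi],
\]
where we used $\|RU(s)\|_{L^1(\nu)}=\eps T\|J(Ts)\|_{L^1(dx)}$ and $T^{-1}\le\eps^2$. The pressure term is
\[
\int_1^s\!\!\int_\Omega R^\gamma\sum_{i,j\le k}(w_i\cdot e_j)\,\partial_j\varphi_i\,d\nu\,ds' .
\]
By \eqref{s2}, replacing $R^\gamma$ by $\varrho^\gamma$ costs $\preceq\eps[\varphi]$. On each cell, $\varrho$ is constant, $\partial_j\varphi_i$ varies by $O(\eps[\varphi])$, and $\int_{Y_n}w_i\cdot e_j\,d\nu=\eps^kK_{ij}$. This gives the third quantity.
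\end{proof}

\begin{proposition}\label{consistency}
The function $\varrho$ satisfies \eqref{approx} with $\beta=\eps^\sigma$.
\end{proposition}

\begin{proof}
Let $\|\psi\|_{W^{3,\infty}}\le1$ and $\eps\le h\le1$. In this proof, $X\approx Y$ means $|X-Y|\preceq h^\sigma+\eps^{1/2}h^{-N}$, and time integrals run over $[1,s]$. We set
\[
\varrho_h=\eta_h*\varrho,\qquad R_h(s,y)=\frac1\theta\int_\Omega\eta_h(y-\eps x')R(s,x)\,d\nu .
\]
Apply \eqref{s4} to $\eta_h*g$ and to its derivatives, with $g\in L^1$ or $g\in L^\infty$. By duality,
\begin{equation}\label{Rh}
\sup_s\|R_h-\varrho_h\|_{W^{1,1}\cap W^{1,\infty}}\lesssim\eps^{1/2}h^{-N}.
\end{equation}

We test \eqref{scont} with $\psi(\eps x')-\eps\sum_i\pi_i(x)\partial_i\psi(\eps x')$, whose gradient is $\eps\sum_i(e_i-\nabla\pi_i)\partial_i\psi+O(\eps^2)$. By \eqref{s3} and \eqref{s4},
\[
\theta\int(\varrho(s)-\varrho(1))\psi\,dy\approx\iint RU^\flat\cdot\nabla\psi\,d\nu\,ds'=:I .
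\]
From \eqref{s3}, \eqref{translation} and \eqref{Rh} we have $\|\tilde R-R_h\|_2\approx0$. Together with \eqref{s1} and \eqref{s2}, this allows us to replace $R$ by $R_h$ in $I$.

By \eqref{scont}, $|\partial_sR_h|\lesssim h^{-N}(\int R|U|^2d\nu)^{1/2}$. Hence $[R_h\nabla\psi]\lesssim h^{-N}$ by \eqref{s1}. Lemma \ref{weakdarcy} and \eqref{Rh} now give
\[
I\approx\iint\varrho^\gamma\Div(R_hK\nabla\psi)\,dy\,ds'\approx\iint\varrho^\gamma\Div(\varrho_hK\nabla\psi)\,dy\,ds' .
\]
Inequality \eqref{mean}, for the probability measure $\eta_h(z)dz$, and \eqref{H} yield $\|\varrho_h^\gamma-\varrho^\gamma\|_2\preceq h$. On the other hand $\|\varrho_h\|_2+\|\nabla\varrho_h\|_2\preceq h^{\sigma-1}$ by \eqref{translation}. Therefore
\[
I\approx\iint\varrho_h^\gamma\Div(\varrho_hK\nabla\psi)=\theta\iint\varrho_h^{\gamma+1}L\psi\approx\theta\iint\varrho^{\gamma+1}L\psi ,
\]
where the last step uses \eqref{translation} with $\ell=\gamma+1$. It remains to take $h=\eps^{1/(4N)}$.
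\end{proof}

\subsection{Convergence of the density}

All the estimates that remain to be proved hold for bounded $t\ge1$ by Theorem \ref{theorem1}, since $\delta(t)\ge1/t$. We may thus assume that $t$ is large. We start with a time average.

\begin{proposition}\label{average}
We have $\displaystyle t^{\omega-1}\int_{t/2}^t\!\int_\Omega|\rho-B|^\gamma dx\,dt'\lesssim\delta(t)^\sigma$.
\end{proposition}

\begin{proof}
Write $t=TS$ with $S=t^{\sigma_0}$, where $\sigma_0\in(0,\frac12]$ will be chosen below. The quantity to be estimated equals
\[
S^{\omega-1}\int_{S/2}^S\!\int_\Omega|R-B|^\gamma d\nu\,ds .
\]
Let $V$ solve \eqref{PME} with $V(1)=\varrho(1)$. By Proposition \ref{consistency}, Lemma \ref{stability} and \eqref{s3},
\begin{equation}\label{RV}
\|R-V\|_\gamma^\gamma\lesssim S^N\eps^\sigma .
\end{equation}
Let $\Lambda=S^{\alpha/2}\ge2$. Take a cutoff $0\le f(y)\le1$, equal to $1$ for $|y|\le\Lambda/2$ and to $0$ for $|y|\ge\Lambda$, with $|\nabla f|\lesssim1/\Lambda$. Then \eqref{s4} and \eqref{tight} give
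\[
M-\theta\int_{|y|\le\Lambda}\varrho(1)\,dy\lesssim\mathfrak m(T^\alpha)+\Lambda^{-1}+\eps^{1/2}.
\]
By Lemma \ref{attraction} and the bound on $\partial_sB$, for $S/2\le s\le S$,
\[
\|V(s)-B(s)\|_{L^1}\lesssim\mathfrak m(t^{\alpha/2})+S^{-\sigma}+\eps^{1/2}.
\]
By (P2), the same bound holds for $S^\omega\|V(s)-B(s)\|_{L^\gamma}^\gamma$. Since $\omega<1$, we conclude by choosing $\sigma_0=\sigma_0(k,\gamma)$ so small that the right side of \eqref{RV} is a negative power of $t$.
\end{proof}

The energy inequality now turns this average into an estimate at each time.

\begin{proof}[Proof of \eqref{main}]
We rescale with $T=t/2$ and $S=2$, and write $\delta=\delta(t)$, so that $\eps\lesssim\delta^\sigma$. We may assume $\delta\le1$. The rescaled energy is
\[
\mathcal E(s)=T^\omega E(Ts)=\mathcal E_{\rm kin}(s)+\frac1{\gamma-1}\int_\Omega R(s)^\gamma d\nu .
\]
By \eqref{kinetic} and \eqref{decayD}, $\int_1^2\mathcal E_{\rm kin}\,ds\lesssim T^{-1}$. With Proposition \ref{average}, we get
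\[
\int_1^2\big(\|R(s)-B(s)\|_{L^\gamma}^\gamma+\mathcal E_{\rm kin}(s)\big)ds\lesssim\tau^2,\qquad\tau:=\delta^\sigma .
\]
There is thus a time $s_*\in(2-\tau,2)$, from which \eqref{energy} holds, where the integrand is $\lesssim\tau$. Let $B_2=B(2)$. As $\|B(s_*)-B_2\|_{L^\gamma}^\gamma\lesssim\tau$, we obtain
\begin{equation}\label{upper}
\|R(s_*)-B_2\|_{L^\gamma}\lesssim\delta^\sigma,\qquad\mathcal E(2)\le\mathcal E(s_*)\le\frac1{\gamma-1}\int B_2^\gamma\,d\nu+C\delta^\sigma .
\end{equation}
By \eqref{s1}--\eqref{s3}, and interpolation of $\tilde R$ between $L^1$ and $L^{2\gamma}$ on $(s_*,2)\times\Omega$,
\[
\int_{s_*}^2\!\int R|U|\,d\nu\,ds\lesssim\eps+\tau^\sigma\lesssim\delta^\sigma .
\]
The function $G=B_2^{\gamma-1}$ is H\"older continuous of order $1-1/\gamma$. Testing \eqref{scont} with $\eta_h*G$, we find
\[
\Big|\int(R(2)-R(s_*))G\,d\nu\Big|\lesssim h^{1-1/\gamma}+h^{-1}\delta^\sigma .
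\]
We optimize in $h$ and use \eqref{upper}. This gives $|\int(R(2)-B_2)G\,d\nu|\lesssim\delta^\sigma$, and then
\[
\mathcal E_{\rm kin}(2)+\frac1{\gamma-1}\int\big(R(2)^\gamma-B_2^\gamma-\gamma B_2^{\gamma-1}(R(2)-B_2)\big)d\nu\lesssim\delta^\sigma .
\]
The integrand is $\gtrsim|R(2)-B_2|^2(R(2)+B_2)^{\gamma-2}$. Hence $\|R(2)-B_2\|_{L^\gamma}\lesssim\delta^\sigma$, directly if $\gamma\ge2$ and by H\"older's inequality otherwise.

Finally, $B_2$ is H\"older continuous with compact support, so $\int B_2\,d\nu=M+O(\eps^{1/\gamma})$. Thus
\[
\int|R(2)-B_2|\,d\nu=2\int(B_2-R(2))_+\,d\nu+M-\int B_2\,d\nu\lesssim\delta^\sigma .
\]
In the original variables, these estimates are \eqref{main}.
\end{proof}

\subsection{Convergence of the velocity}

\begin{proof}[Proof of \eqref{darcy}]
We rescale with $T=t$ and $S=2$, and set $v=-\nabla B^\gamma$. By \eqref{barenblatt}, $Kv=\alpha\theta y/s$ on the support of $B$, so
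\[
\int Kv\cdot v\,dy=\frac{k\alpha\theta}s\int B^\gamma dy=-\frac d{ds}\,\frac\theta{\gamma-1}\int B^\gamma dy .
\]
We apply \eqref{energy} between times $s\uparrow1$ and $s=2$, and evaluate the energies with \eqref{main}. This gives
\begin{equation}\label{aUU}
\int_1^2\!\!\int a(U,U)\,d\nu\,ds\le\int_1^2\!\!\int Kv\cdot v\,dy\,ds+C\delta^\sigma .
\end{equation}

Let $\varphi=\eta_h*v$ with $h\le1$. The field $v$ is bounded, compactly supported and of bounded variation, so $\|\varphi-v\|_2^2\lesssim h$. Also $[\varphi]\lesssim h^{-N}$. Recall that $\varrho$ is constant on cells and that $B^\gamma$ is Lipschitz. By \eqref{s2} and \eqref{main}, the function $\varrho^\gamma-B^\gamma$ is therefore $O(\delta^\sigma)$ in $L^1(ds\,dy)$ on the support of $\varphi$. Lemma \ref{weakdarcy} yields
\[
\int_1^2\!\!\int a(U,\Psi_\varphi)\,d\nu\,ds=\int_1^2\!\!\int Kv\cdot\varphi\,dy\,ds+O(\delta^\sigma h^{-N}).
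\]
Freezing $\varphi$ on each cell and using the definition of $K$, we also have
\[
\int_1^2\!\!\int a(\Psi_\varphi,\Psi_\varphi)\,d\nu\,ds=\int_1^2\!\!\int K\varphi\cdot\varphi\,dy\,ds+O(\eps h^{-N}).
\]
Together with \eqref{aUU}, these two relations give
\[
\mu\|\nabla_x(U-\Psi_\varphi)\|_2^2\le\int_1^2\!\!\int K(v-\varphi)\cdot(v-\varphi)\,dy\,ds+C\delta^\sigma h^{-N}.
\]
By \eqref{poincare}, $\|U-\Psi_v\|_2^2\lesssim h+\delta^\sigma h^{-N}$. Taking for $h$ a small power of $\min(\delta,1)$, we get \eqref{darcy}. This ends the proof of Theorem \ref{theorem2}.
\end{proof}

\section{Existence of solutions}

In unbounded domains, the usual existence theorems give \eqref{energy} only for $t_1=0$ (see \cite{NS}). To obtain it for almost every $t_1$, one must show that no energy escapes to infinity along the approximation. This follows from Section 4.

\begin{proposition}\label{existence}
For all data of finite mass and energy, there exists a solution in the sense of Definition \ref{weak}.
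\end{proposition}

\begin{proof}
For a large integer $j$, consider the quotient $\Omega/j\Z^k$, identified with $\Omega\cap\{x'\in[-j/2,j/2)^k\}$, and restrict the data to it. This is a bounded region with smooth no-slip walls and periodic conditions in $x'$. The construction of \cite{FNP} applies to it, and gives a solution $(\rho_j,u_j)$ satisfying (i)--(iv), with mass at most $M$ and energy $E_j\le E_0$.

The compactness theory of Lions and Feireisl is local in space (see \cite{Lions,FNP} and \cite[Chapter 7]{NS}). It provides a subsequence converging to a pair $(\rho,u)$ which satisfies (i)--(iii). On bounded subsets of $[0,\infty)\times\overline\Omega$, we have $\rho_j\to\rho$ in $L^1$, $u_j\rightharpoonup u$ in $L^2_tH^1_x$, and $\rho_j|u_j|^2\to\rho|u|^2$ against smooth test functions.

The proofs of Proposition \ref{pressure} and of \eqref{high} hold on the quotients, with the same constants. Hence
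\[
\int_0^\infty\!\!\int_{\rho_j>A}\rho_j^{\gamma+\gamma/q}\,dx\,dt\lesssim1 .
\]
Since $\|\rho_ju_j(t)\|_{L^1}\lesssim1$, we also have $\int_{|x'|>2r}\rho_j(t)\le\mathfrak m(r)+Ct/r$. These two bounds imply that $\rho_j\to\rho$ in $L^\gamma((0,t)\times\Omega)$ for each $t$. Moreover,
\[
\int_0^t\!\!\int_{|x'|>2r}\rho_j|u_j|^2\le\sup_{[0,t]}\|\rho_j\|_{L^{3/2}(|x'|>2r)}\int_0^t\|u_j\|_{L^6}^2 .
\]
By interpolation between $L^1$ and $L^\gamma$, the right side tends to $0$ as $r\to\infty$, uniformly in $j$. Thus $\int\zeta'E_j\,dt\to\int\zeta'E\,dt$ for every $\zeta\in C_c^\infty([0,\infty))$. For $\zeta\ge0$, the energy inequality of $(\rho_j,u_j)$ gives in the limit
\[
-\int_0^\infty\zeta'E\,dt+\int_0^\infty\zeta\int_\Omega a(u,u)\,dx\,dt\le\zeta(0)E_0 .
\]
This is \eqref{energy} for $t_1=0$ or almost every $t_1$, and for almost every $t_2$. It extends to all $t_2$, because $E$ is a convex lower semicontinuous functional of the weakly continuous pair $(\rho,J)$.
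\end{proof}

\end{document}
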